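\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbf G}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\img}{img}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
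\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Splitting the diagonal off short resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  For a representation $V$ of a reductive group $G$ in characteristic zero, we construct a linear complex of length $\dim V-\dim G$ which resolves the direct sum of the diagonal and a vector bundle on every separated open substack of $[V/G]$.
  We also split the diagonal off a complex of external products of length $\dim X$ when $X$ is an arbitrary GIT quotient of a smooth affine variety, and when $X$ is a globally $F$-regular projective variety.
  In the last case the splitting characterizes global $F$-regularity.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that short resolutions of the diagonal exist far outside of toric geometry, provided that the diagonal is allowed to appear as a direct summand. Here a complex on $X\times X$ is \emph{short} if it has length $\dim X$ and its terms are finite sums of external products $\mathcal A\boxtimes\mathcal B$ of coherent sheaves. We construct such complexes for all quotients of representations of reductive groups in characteristic zero, and for all globally $F$-regular projective varieties in positive characteristic. For stable quotients the complexes are also linear.

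The model is Beilinson's resolution on projective space \cite{Bei78}. Short resolutions for toric varieties were found by Hanlon--Hicks--Lazarev \cite{HHL24} and Favero--Huang \cite{FH23}; see also \cite{BS24,BE24}. Yang \cite{Yan26} recently showed that they can be chosen to be linear. These constructions rely on the combinatorics of a torus action. Outside of the toric setting, short resolutions were known in special situations, such as Grassmannians \cite{Kap88}, fine quiver moduli, where the diagonal is a degeneracy locus of the expected codimension \cite{BeFr24}, and certain varieties with a tilting bundle \cite{BF12}. To our knowledge, the best bound available for a general GIT quotient or a general Fano variety was $2\dim X$, even when summands are allowed \cite{BF12,LP26}.

Fix an algebraically closed field $k$ of characteristic zero, a reductive group $G$ over $k$, and a finite dimensional representation $V$. Let $S=k[V\times V]$, with its action of $\GG=G\times G$ and its standard grading. If $G$ acts properly on an invariant open set $U\subseteq V$, for instance on the stable locus of a character, then $X=[U/G]$ is a smooth separated Deligne--Mumford stack. An equivariant free $S$-module gives a sum of external products of vector bundles on $X\times X$. Write $\cO_\Delta=\Delta_*\cO_X$. Our main theorem gives one complex that works for all choices of $U$.

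\begin{theorem}
  \label{thm:linear}
  Suppose that $d=\dim V-\dim G\geq 0$. There is a linear complex
  \[F=(F_0\leftarrow F_1\leftarrow\cdots\leftarrow F_d)\]
  of finitely generated equivariant free $S$-modules with the following property. For every invariant open set $U\subseteq V$ on which $G$ acts properly, the associated complex on $X\times X$, where $X=[U/G]$, is a resolution of $\cO_\Delta\oplus\cE$ for a vector bundle $\cE$.
\end{theorem}

The length is optimal, since the diagonal has codimension $d$. For a torus, the modules of \cite{Yan26} give such a complex with $\cE=0$ on a complete simplicial toric variety. For a general group we do not know whether $\cE$ can be removed.

The approach is to extend the diagonal to $V\times V$ in two ways. The first extension is the module $k[G\times V]$. It has no higher cohomology, but it is usually not finitely generated. The second comes from a compactification of $G$ through the Kempf--Lascoux--Weyman technique \cite{Wey03}. It is a finite linear complex with no terms above homological degree $d$, but it does have terms in negative degrees. There is a map from the second extension to the first. Because $G$ is reductive, this map is a map of complexes, so it ignores the negative terms. The use of compactified group actions to produce kernels appears in \cite{BDF17}. Brown and Erman \cite{BE24} obtained the toric bound from a Cohen--Macaulay module supported on a closure of the diagonal, and the truncation argument is our substitute for that module.

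A main motivation for the toric results was the virtual Hilbert syzygy theorem proposed in \cite{BES20}. We obtain the following version for arbitrary reductive groups. A \emph{tautological bundle} on $[U/G]$ is the vector bundle attached to a representation of $G$.

\begin{corollary}
  \label{cor:syzygy}
  Suppose that $k[V]^G=k$, and that the semistable locus $U$ of a character of $G$ is nonempty and equal to the stable locus. Let $E$ be a coherent sheaf on $X=[U/G]$.
  \begin{enumerate}
  \item For some vector bundle $E'$, the sheaf $E\oplus E'$ has a resolution by tautological bundles of length at most $\dim X$.
  \item The sheaf $E$ itself has such a resolution of length at most $\dim X+1$.
  \end{enumerate}
\end{corollary}

If we give up linearity, then no hypothesis on stabilizers or singularities is needed, and $V$ may be replaced by any smooth affine variety. For a good quotient $q:U\to X$ and a representation $W$, let $\cM_W=(W\otimes q_*\cO_U)^G$ be the sheaf of covariants.

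\begin{theorem}
  \label{thm:singular}
  Let $Z$ be a smooth affine $G$-variety in characteristic zero, let $U\subseteq Z$ be an invariant open set, and let $q:U\to X$ be a good quotient onto a variety $X$. Then $\cO_\Delta$ is a direct summand, in the derived category of $X\times X$, of a complex of length $\dim X$ whose terms are finite sums of sheaves $\cM_W\boxtimes\cM_{W'}$.
\end{theorem}

This covers the GIT moduli spaces of hypersurfaces and of point configurations, quiver moduli for every dimension vector and stability parameter, and all of the affine quotients $\Spec k[V]^G$.

In positive characteristic, no group is needed. Let $X$ be a normal Cohen--Macaulay projective variety of dimension $d\geq1$ over an algebraically closed field of characteristic $p$. Fix a finite generically \'etale morphism $f:X\to\PP^d$, and set $\Gamma=X\times_{\PP^d}X$. For $e\geq1$ and an ample line bundle $L$, define the following sheaf on $X\times X$, where $\Fr$ is the absolute Frobenius:
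\[D_{e,L}=\Fr^e_*\bigl(\cO_\Gamma\otimes(L\boxtimes\cO_X)\bigr).\]

\begin{theorem}
  \label{thm:frobenius}
  The sheaf $D_{e,L}$ has a resolution of length $d$ whose $i$th term is
  \[\Fr^e_*\bigl(L\otimes f^*\cO(-i)\bigr)\boxtimes\Fr^e_*\bigl(f^*\Omega^i(i)\bigr).\]
  Moreover, $X$ is globally $F$-regular if and only if $\cO_\Delta$ is a direct summand of $D_{e,L}$ for some $e\geq 1$ and some ample $L$.
\end{theorem}

Globally $F$-regular varieties include all Schubert varieties \cite{LRT06}. They also include the reductions of any log Fano variety modulo all sufficiently large primes \cite{SS10}. In this generality the summand cannot be avoided; see Remark~\ref{rem:sharp}.

The least possible length of a complex of external products containing the diagonal as a summand is measured by the \emph{diagonal dimension} $\Ddim X$ of Ballard and Favero \cite{BF12}; see also \cite{EL21}. It can exceed $\dim X$, as it does for every smooth projective curve of positive genus \cite{Ola21}. Our constructions determine it for two large classes of varieties.

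\begin{corollary}
  \label{cor:ddim}
  A smooth variety $X$ satisfies $\Ddim X=\dim X$ in each of the following cases.
  \begin{enumerate}
  \item The characteristic is zero, and $X$ is the image of a proper morphism from a good quotient of an open subset of a smooth affine variety by a reductive group.
  \item The characteristic is positive, and $X$ is projective and globally $F$-regular.
  \end{enumerate}
  In particular, the equality holds for the reduction of a smooth Fano variety modulo every sufficiently large prime.
\end{corollary}

\section{Background}
\label{sec:background}

Throughout, $k$ is algebraically closed, and a variety is an integral separated scheme of finite type over $k$. Reductive groups may be disconnected. Complexes are indexed homologically when the index is a subscript and cohomologically when it is a superscript. The characteristic is zero in Sections~\ref{sec:truncation}--\ref{sec:singular}.

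\subsection*{Equivariant Modules and Quotients}

Let $H$ be a reductive group in characteristic zero acting on a finitely generated $k$-algebra $R$. An \emph{equivariant free module} is one of the form $W\otimes R$ for a finite dimensional representation $W$. Every finitely generated equivariant module is a quotient of one of these. Taking invariants is exact, so an equivariant module that is finitely generated and projective over $R$ is a projective object in the category of all equivariant $R$-modules.

Let $Z$ be a smooth affine $G$-variety. The group $\GG=G\times G$ acts on $G\times Z$ by
\[(h_1,h_2)\cdot(h,z)=(h_2hh_1^{-1},h_1z),\]
and the action map
\[a:G\times Z\to Z\times Z,\qquad a(h,z)=(z,hz),\]
is equivariant. Through $a$, we regard
\[A:=k[G\times Z]\]
as an equivariant $k[Z\times Z]$-module. If $U\subseteq Z$ is open and invariant, then $a^{-1}(U\times U)=G\times U$. The restriction of $A$ to $U\times U$ is therefore the sheaf $\cO_\Delta$ for the stack $[U/G]$. The action on $U$ is \emph{proper} if $G\times U\to U\times U$ is proper.

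Each irreducible representation of $\GG$ has the form $W\boxtimes W'$. Thus an equivariant free $k[Z\times Z]$-module restricts to a sum of external products of tautological bundles.

We will use the following standard results in characteristic zero.
\begin{enumerate}
\item[(R1)] A reduced scheme of finite type with an action of an algebraic group has a resolution of singularities given by a sequence of blowups in invariant centers, which is an isomorphism over the smooth locus \cite[Chapter~3]{Kol07}.
\item[(R2)] If $Y$ is smooth and $\pi$ is a proper morphism which is birational onto its image, then $R^i\pi_*\omega_Y=0$ for $i>0$. If the image is smooth, then $R\pi_*\cO_Y$ is its structure sheaf \cite[Section~4.3]{Laz04}.
\item[(R3)] If $\nu:X'\to X$ is a proper surjection of varieties and $X$ is smooth, then $\cO_X\to R\nu_*\cO_{X'}$ has a left inverse \cite{Kov00}, \cite[Theorem~2.12]{Bha12}.
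\end{enumerate}

\subsection*{Global $F$-regularity}

A normal variety $X$ in characteristic $p$ is \emph{globally $F$-regular} if for every effective divisor $C$ there is an $e\geq1$ such that $\cO_X\to\Fr^e_*\cO_X(C)$ has a left inverse. Such a variety is Cohen--Macaulay, and every smooth affine variety is globally $F$-regular. We need two results of Schwede and Smith.
\begin{enumerate}
\item[(F1)] If $\cO_X\to\Fr^e_*\cO_X(C)$ has a left inverse for one effective divisor $C$ and one $e\geq 1$, and $X\setminus C$ is globally $F$-regular, then so is $X$ \cite[Theorem~3.9]{SS10}.
\item[(F2)] The reduction of a log Fano variety of characteristic zero is globally $F$-regular at all closed points of a dense open subset of the base of a model \cite[Theorem~5.1]{SS10}.
\end{enumerate}

\subsection*{Diagonal Dimension}

\begin{definition}
  For a smooth variety $X$, the \emph{diagonal dimension} $\Ddim X$ is the least $m$ such that $\cO_\Delta$ is a direct summand of an iterated extension of $m+1$ objects, each of which is a finite direct sum of external products of perfect complexes.
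\end{definition}

One always has $\dim X\leq\Ddim X\leq 2\dim X$, by \cite[Proposition~7.17]{Rou08} and \cite[Lemma~2.16]{BF12}.

\section{Truncating Complexes}
\label{sec:truncation}

For a complex $P$, let $P_{\geq0}$ be the quotient complex obtained by discarding the terms of negative homological degree. Truncating in this way changes the homology in degree $0$. The next lemma gives a situation in which the original homology survives as a summand.

\begin{lemma}
  \label{lem:truncation}
  Let $H$ be a reductive group acting on $\Spec R$. Let $P$ be a bounded complex of equivariant modules that are finitely generated and projective over $R$. Let $A$ be any equivariant module, placed in degree $0$, and let $\phi:P\to A$ be a morphism in the derived category of equivariant modules.
  \begin{enumerate}
  \item The morphism $\phi$ factors through $P\to P_{\geq0}$.
  \item Suppose that $\phi$ is an isomorphism over an invariant open set $\Omega\subseteq\Spec R$. Then $P_{\geq0}|_\Omega$ is an equivariant resolution of $A|_\Omega\oplus\cE$ for an equivariant vector bundle $\cE$ on $\Omega$.
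  \end{enumerate}
\end{lemma}

\begin{proof}
  The terms of $P$ are projective objects, so $\phi$ is represented by a map of complexes. Such a map is a homomorphism $\phi_0:P_0\to A$ with $\phi_0\partial_1=0$. It also defines a map $P_{\geq0}\to A$, which proves (1).

  For (2), restrict to $\Omega$. There $P$ has homology only in degree $0$, so $P_{\geq0}$ is a resolution of $\coker\partial_1$. Set $\cE=\img\partial_0$. The exact sequence
  \[0\to\cE\to P_{-1}\to P_{-2}\to\cdots\]
  is finite, and so $\cE$ is locally free. We also have an exact sequence
  \[0\to H_0(P)\to\coker\partial_1\to\cE\to0.\]
  The map $\coker\partial_1\to A$ induced by $\phi_0$ restricts to an isomorphism on $H_0(P)$. Hence this sequence splits equivariantly, and its first term is $A|_\Omega$.
\end{proof}

It is important that the lemma is applied on the affine scheme $\Spec R$. The restrictions of the $P_i$ to $\Omega$ are usually not projective, and there is no corresponding statement for a morphism that is defined only over $\Omega$.

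\section{Linear Resolutions of the Diagonal}
\label{sec:linear}

In this section $Z=V$ is a representation. Set $n=\dim V$ and $g=\dim G$, so that $d=n-g$. Sending $h\in G$ to its graph $\{(v,hv)\}$ gives a $\GG$-equivariant morphism $G\to\Gr(n,V\oplus V)$.

\begin{lemma}
  \label{lem:compactification}
  There is a smooth projective $\GG$-scheme $\Gbar$ containing $G$ as a dense open subset, such that the graph morphism extends to $\Gbar$. It carries an equivariant ample line bundle $L$ whose restriction to $G$ is equivariantly trivial.
\end{lemma}

\begin{proof}
  Choose a closed embedding $G\subseteq\mathrm{SL}(W)$. It realizes $G$ as a locally closed $\GG$-stable subscheme of the projective completion $\PP$ of the vector space $\End(W)$. Take the closure of $G$ in $\PP\times\Gr(n,V\oplus V)$ and resolve it using (R1). The result is obtained by invariant blowups, so it has an equivariant ample line bundle $L$.

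  The group $\GG$ acts transitively on $G$, and the stabilizer of the identity is the diagonal copy of $G$. Thus $L|_G$ is given by a character $\chi$ of $G$. Twisting $L$ by the character $(h_1,h_2)\mapsto\chi(h_1)^{-1}$ makes this restriction trivial.
\end{proof}

Pull back the tautological sequence of the Grassmannian to get an exact sequence
\[0\to\cS\to(V\oplus V)\otimes\cO_{\Gbar}\to\cQ\to0\]
in which $\cS$ and $\cQ$ have rank $n$. By Serre duality and Serre vanishing, we may fix an integer $t$ such that
\begin{equation}
  \label{eq:vanishing}
  H^i\bigl(\Gbar,\textstyle\bigwedge^j\cQ^\vee\otimes L^{-t}\bigr)=0\qquad\text{for all } j \text{ and all } i\neq g.
\end{equation}

\begin{definition}
  \label{def:complex}
  Let $B$ be the complex of equivariant free $S$-modules with terms
  \[B_i=H^g\bigl(\Gbar,\textstyle\bigwedge^{g+i}\cQ^\vee\otimes L^{-t}\bigr)\otimes S,\qquad -g\leq i\leq d.\]
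  Its differentials are induced by the contraction maps $\bigwedge^{j}\cQ^\vee\to\bigwedge^{j-1}\cQ^\vee\otimes(V\oplus V)^*$.
\end{definition}

Since $(V\oplus V)^*$ is the space of linear forms in $S$, the complex $B$ is linear.

\begin{proposition}
  \label{prop:comparison}
  There is a morphism $\phi:B\to A=k[G\times V]$ in the derived category of equivariant $S$-modules which is an isomorphism over $U\times U$ for every invariant open set $U\subseteq V$ on which $G$ acts properly.
\end{proposition}

\begin{proof}
  Let $Y\subseteq\Gbar\times V\times V$ be the total space of $\cS$, and let $\pi:Y\to V\times V$ be the projection. The part of $Y$ lying over $G\subseteq\Gbar$ is a dense open subset. It is isomorphic to $G\times V$, and $\pi$ restricts to the action map $a$ on it.

  The subscheme $Y$ is the zero locus of a regular section of the pullback of $\cQ$. So $\cO_Y\otimes L^{-t}$ has an equivariant Koszul resolution on $\Gbar\times V\times V$ whose $j$th term is the pullback of $\bigwedge^j\cQ^\vee\otimes L^{-t}$. By \eqref{eq:vanishing}, each of these terms has cohomology only in degree $g$. It follows that $R\Gamma(Y,L^{-t})$ is computed by applying $H^g$ to each term and shifting by $g$. That is,
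  \[B\cong R\Gamma(Y,L^{-t}).\]
  Let $\phi$ be restriction to the affine open set $G\times V\subseteq Y$, followed by the trivialization of $L$ on $G$.

  Now suppose that $G$ acts properly on $U$. The intersection of $\pi^{-1}(U\times U)$ with $G\times V$ is $G\times U$, so $G\times U$ is dense in $\pi^{-1}(U\times U)$. It is also closed there, because it is proper over $U\times U$. Hence $\pi^{-1}(U\times U)=G\times U$, and $\phi$ is an isomorphism over $U\times U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
  Set $F=B_{\geq0}$. This is a linear complex of equivariant free modules in degrees $0,\ldots,d$, and it does not depend on $U$. Apply Lemma~\ref{lem:truncation}(2) to the morphism of Proposition~\ref{prop:comparison}, with $\Omega=U\times U$. Since $A|_{U\times U}$ is $\cO_\Delta$, the theorem follows.
\end{proof}

For a special choice of $t$, the negative terms of $B$ may already vanish.

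\begin{example}
  \label{ex:grassmannian}
  Let $G=\mathrm{GL}_r$ and $V=(k^r)^{\oplus m}$ with $m\geq r$, so that the Grassmannian $\Gr(r,m)$ is one of the quotients. We may take $\Gbar=\Gr(r,k^r\oplus k^r)$ and $L=\cO(1)$. Then $\cQ=\cQ_0^{\oplus m}$, where $\cQ_0$ is the universal quotient bundle, and $\bigwedge^j\cQ^\vee$ is a sum of Schur functors $S_\lambda\cQ_0^\vee$ with $|\lambda|=j$.

  Take $t=r$. By Serre duality and Bott's theorem, $S_\lambda\cQ_0^\vee(-r)$ has no cohomology when $\lambda_r<r$, and it has only top cohomology when $\lambda_r\geq r$. The second case forces $j\geq r^2=g$. So $B_i=0$ for $i<0$, and $\cE=0$. This recovers a classical linear resolution supported on a determinantal variety \cite[Chapter~6]{Wey03}.
\end{example}

The smallest case in which the splitting is visible is the following.

\begin{example}
  In Example~\ref{ex:grassmannian}, take $r=1$, $m=2$, and $t=2$. Then $S=k[x_1,x_2,y_1,y_2]$ and $X=\PP^1$. In suitable bases, $B$ is the complex $S\xleftarrow{\partial_0}S^4\xleftarrow{\partial_1}S^3$ with
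  \[\partial_0=\begin{pmatrix}x_2&y_2&-x_1&-y_1\end{pmatrix},\qquad
  \partial_1=\begin{pmatrix}x_1&y_1&0\\0&x_1&y_1\\x_2&y_2&0\\0&x_2&y_2\end{pmatrix}.\]
  The row vector $(x_2,0,-x_1,0)$ annihilates $\partial_1$ modulo $x_1y_2-x_2y_1$. On the cycles $(y_2,-x_2,0,0)$ and $(0,0,y_1,-x_1)$ it takes the values $x_2y_2$ and $-x_1y_1$, which have no common zero on the diagonal. Together with $\partial_0$, it identifies the cokernel of $\partial_1$ on $\PP^1\times\PP^1$ with the direct sum of a line bundle on $\Delta$ and a line bundle on $\PP^1\times\PP^1$.
\end{example}

\subsection*{Virtual Resolutions}

We now work under the hypotheses of Corollary~\ref{cor:syzygy}. The stack $X$ is smooth of dimension $d$, and its coarse space is projective. A power of the given character defines a tautological line bundle $\cO_X(1)$ which is pulled back from a very ample line bundle on the coarse space.

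\begin{proof}[Proof of Corollary~\ref{cor:syzygy}]
  For (1), let $p_1,p_2:X\times X\to X$ be the projections. The sheaf $\cO_\Delta\oplus\cE$ is flat over the first factor, so the resolution of Theorem~\ref{thm:linear} stays exact after tensoring with $p_1^*E(r)$. For $r\gg0$, Serre vanishing shows that all of the sheaves in the resulting exact sequence are acyclic for $p_{2*}$. The pushforward of a term $(\cW\otimes E(r))\boxtimes\cW'$ is the tautological bundle $H^0(X,\cW\otimes E(r))\otimes\cW'$. We get a tautological resolution of length at most $d$ of
  \[E(r)\oplus p_{2*}\bigl(p_1^*E(r)\otimes\cE\bigr).\]
  The second summand is locally free, since $p_1^*E(r)\otimes\cE$ is flat over the second factor and has no higher direct images. Twisting by $\cO_X(-r)$ proves (1).

  For (2), write $R=k[V]$ and $N=V\setminus U$. We first observe that a finitely generated equivariant projective $R$-module $P$ is equivariantly free. Lift the fiber $W$ of $P$ at the origin to a subrepresentation of $P$. The map $W\otimes R\to P$ is an isomorphism outside of a closed invariant set that misses the origin. Since $R^G=k$, every nonempty closed invariant set contains the origin, and so this map is an isomorphism.

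  Extend $E$ to a finitely generated equivariant $R$-module and dualize a finite free resolution of it. This gives a bounded complex $C$ of equivariant free modules such that
  \begin{equation}
    \label{eq:C}
    C^j=0\text{ for }j<0\qquad\text{and}\qquad C|_X\cong R\sHom(E,\cO_X).
  \end{equation}
  Let $i$ be the largest index with $H^i(C)\neq0$, and suppose that $i\geq d+2$. We will lower $i$ while preserving \eqref{eq:C}.

  The isotypic components of $H^i(U,C)$ are computed by the groups $\Ext^i_X(E\otimes\cW,\cO_X)$ for tautological bundles $\cW$. These vanish because $i>d$. Indeed, the $j$th Ext sheaf is supported in codimension at least $j$, and so it has no cohomology above degree $d-j$. Therefore $H^i_N(C)\to H^i(C)$ is surjective.

  Choose $d+1$ sections of $\cO_X(1)$ without a common zero. They are semi-invariants $f_0,\ldots,f_d\in R$ whose common zero set is $N$. Let $K_s$ be the equivariant Koszul complex on $f_0^s,\ldots,f_d^s$, placed in cohomological degrees $-d-1,\ldots,0$. Then
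  \[H^i_N(C)=\varinjlim_s H^i\bigl(\Hom_R(K_s,C)\bigr).\]
  Pick a finite dimensional subrepresentation $W\subseteq H^i(C)$ which generates this module. Its inclusion lifts equivariantly to $H^i(\Hom_R(K_s,C))$ for some $s$. The lift gives a map of complexes $W\otimes K_s[-i]\to C$ which is surjective on $H^i$. The cone of this map has no cohomology in degrees $\geq i$. It has the same restriction to $X$ as $C$, and its new terms lie in degrees $i-d-2,\ldots,i-1$. These degrees are nonnegative, so the cone satisfies \eqref{eq:C}.

  By repeating this step, we may assume that $H^j(C)=0$ for $j>d+1$. The kernel of $C^{d+1}\to C^{d+2}$ is then projective, hence free. So $C$ is equivalent to a complex of equivariant free modules in degrees $0,\ldots,d+1$. Its dual restricts to the required resolution of $E$.
\end{proof}

\section{Singular Quotients}
\label{sec:singular}

In the presence of strictly semistable points, the morphism $\phi$ of Proposition~\ref{prop:comparison} need not be an isomorphism over $U\times U$, and we need another way to map the diagonal into the complex. For this reason we use the structure sheaf in place of $L^{-t}$. The bound on the length then comes from Grauert--Riemenschneider vanishing.

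Let $Z$ be a smooth affine $G$-variety of dimension $n$, and let $U\subseteq Z$ be a nonempty invariant open set. Let $q:U\to X$ be any dominant $G$-invariant morphism to a variety of dimension $d$. For a complex $M$ of equivariant $k[Z\times Z]$-modules, define
\[\Phi(M)=\bigl(R(q\times q)_*(M|_{U\times U})\bigr)^{\GG}.\]
By the K\"unneth formula,
\begin{equation}
  \label{eq:kunneth}
  \Phi\bigl((W\boxtimes W')\otimes k[Z\times Z]\bigr)=(W\otimes Rq_*\cO_U)^G\boxtimes(W'\otimes Rq_*\cO_U)^G.
\end{equation}
Moreover, $\Phi(A)=\Delta_*(Rq_*\cO_U)^G$.

\begin{proposition}
  \label{prop:factorization}
  There is a complex $F=(F_0\leftarrow\cdots\leftarrow F_d)$ of equivariant free $k[Z\times Z]$-modules such that the natural map $\cO_\Delta\to\Delta_*(Rq_*\cO_U)^G$ factors through $\Phi(F)$.
\end{proposition}

\begin{proof}
  Let $U^\circ\subseteq U$ be the locus where $q$ is smooth. It is open and invariant, and it is dense by generic smoothness. The fiber product $\Gamma^\circ=U^\circ\times_XU^\circ$ is a smooth, locally closed, $\GG$-stable subscheme of $Z\times Z$ of pure codimension $d$. Using (R1), let $Y$ be an equivariant resolution of its closure which is an isomorphism over $\Gamma^\circ$. Let $\pi:Y\to Z\times Z$ be the induced projective morphism, and set
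  \[B=R\Gamma(Y,\cO_Y).\]

  First we bound the length of $B$. Grothendieck duality and (R2) give
  \[R\sHom(R\pi_*\cO_Y,\cO_{Z\times Z})\cong\bigl(\pi_*\omega_Y\otimes\omega_{Z\times Z}^{-1}\bigr)[-d].\]
  So the dual of $B$ is a finitely generated equivariant module placed in cohomological degree $d$. Since $Z\times Z$ is smooth, this module has a finite equivariant projective resolution $Q$, and we may take $Q_0,\ldots,Q_d$ to be equivariantly free. Dualizing again, $B$ is isomorphic to the complex $P$ with $P_i=Q_{d-i}^\vee$. It has no terms above degree $d$, and $F=P_{\geq0}$ is a complex of equivariant free modules.

  Next we map $B$ to $A$. The action map sends $G\times U^\circ$ into $\Gamma^\circ$, so it lifts to an equivariant rational map $G\times Z\dashrightarrow Y$. Resolve the closure of the graph of this map. We get a smooth $\GG$-scheme $Y'$ with equivariant morphisms $\rho:Y'\to G\times Z$ and $Y'\to Y$ over $Z\times Z$, where $\rho$ is projective and birational. By (R2), $R\Gamma(Y',\cO_{Y'})=A$. Pullback along $Y'\to Y$ therefore gives a morphism $\phi:B\to A$. By Lemma~\ref{lem:truncation}(1), it factors through $F$.

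  Finally we map $\cO_\Delta$ to $\Phi(B)$. Set $Y_U=\pi^{-1}(U\times U)$. The morphism $Y_U\to X\times X$ sends the dense subset $\Gamma^\circ$ into the diagonal. Since $Y_U$ is reduced and $X$ is separated, it is the composite of an invariant morphism $r:Y_U\to X$ with $\Delta$. Hence
  \[\Phi(B)=\Delta_*(Rr_*\cO_{Y_U})^{\GG},\]
  and pullback along $r$ gives a map $\cO_\Delta\to\Phi(B)$. The morphisms from $\rho^{-1}(G\times U)$ to $Y_U$ and to $G\times U$ are both morphisms over $X$. So the composite
  \[\cO_\Delta\to\Phi(B)\to\Phi(F)\to\Phi(A)\]
  is pullback along $G\times U\to X$, which is the natural map in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
  A good quotient is an affine morphism and satisfies $(q_*\cO_U)^G=\cO_X$. Thus $\Phi$ is exact, and the natural map in Proposition~\ref{prop:factorization} is the identity of $\cO_\Delta$. So $\cO_\Delta$ is a direct summand of $\Phi(F)$. By \eqref{eq:kunneth}, the terms of $\Phi(F)$ are finite sums of sheaves $\cM_W\boxtimes\cM_{W'}$.
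\end{proof}

\section{Resolutions from the Frobenius}
\label{sec:frobenius}

Now let $k$ have characteristic $p$, and let $X$, $f$, and $\Gamma$ be as in Theorem~\ref{thm:frobenius}. A finite generically \'etale morphism $f$ always exists, for instance a general linear projection. It is flat because $X$ is Cohen--Macaulay. Write $I$ for the ideal of $\Delta$ in $X\times X$, and set
\[M_L=\cO_\Gamma\otimes(L\boxtimes\cO_X).\]

The sheaf $M_L$ inherits a short resolution from projective space, and the diagonal is one of the components of its support. The diagonal does not split off from $M_L$, because it meets the other components along the ramification locus of $f$. We will see that global $F$-regularity is exactly the condition under which the Frobenius removes this obstruction. The idea that the different of a Noether normalization controls Frobenius splittings comes from the theory of test elements of Hochster and Huneke \cite{HH90}.

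\begin{lemma}
  \label{lem:different}
  There is an ample line bundle $L$ and a map $\cO_\Delta\to M_L$ whose composite with the restriction $M_L\to\Delta_*L$ is given by a nonzero section $s\in H^0(X,L)$.
\end{lemma}

\begin{proof}
  The sheaf $\mathcal H=\sHom_{X\times X}(\cO_\Delta,\cO_\Gamma)$ is a coherent sheaf on $\Delta\cong X$. Restriction to the diagonal gives a map $\mathcal H\to\cO_X$. Since $f$ is generically \'etale, $\Gamma$ and $\Delta$ coincide near the generic point of $\Delta$, and so this map is an isomorphism at that point. Choose an ample $L$ such that $\mathcal H\otimes L$ is globally generated. Some section of $\mathcal H\otimes L$ then has nonzero image in $H^0(X,L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frobenius}]
  Beilinson's resolution of the diagonal of $\PP^d$ has $i$th term $\cO(-i)\boxtimes\Omega^i(i)$ for $0\leq i\leq d$. Its pullback along the flat morphism $f\times f$ is a resolution of $\cO_\Gamma$. Tensor it with $L\boxtimes\cO_X$ and apply the exact functor $\Fr^e_*$. Since $k$ is perfect, $\Fr^e_*$ commutes with external products. This gives the stated resolution of $D_{e,L}=\Fr^e_*M_L$.

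  Suppose that $X$ is globally $F$-regular, and choose $L$ and $s$ as in Lemma~\ref{lem:different}. For some $e\geq 1$ there is a map $\sigma:\Fr^e_*L\to\cO_X$ with $\sigma(s)=1$. The Frobenius commutes with $\Delta$, so we obtain maps
  \[\cO_\Delta\to\Fr^e_*\cO_\Delta\to\Fr^e_*M_L\to\Delta_*\Fr^e_*L\xrightarrow{\Delta_*\sigma}\cO_\Delta.\]
  The image of $1$ in the fourth sheaf is $s$, so the composite is the identity. Hence $\cO_\Delta$ is a direct summand of $D_{e,L}$.

  Conversely, suppose that $L$ is ample and that $\iota:\cO_\Delta\to\Fr^e_*M_L$ has a left inverse $\tau$. The section $m=\iota(1)\in H^0(M_L)$ is annihilated by the Frobenius power $I^{[p^e]}$. We claim that $Im=0$.

  The scheme $\Gamma$ is finite and flat over $X$, so its associated points lie over the generic point of $X$. One of these is the generic point of $\Delta$, where $I\cO_\Gamma$ vanishes. At the others, $I$ is the unit ideal, and so $m$ vanishes. Thus $Im$ vanishes at every associated point of $M_L$, which proves the claim.

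  Let $s\in H^0(X,L)$ be the restriction of $m$ to the diagonal. The kernel of $M_L\to\Delta_*L$ vanishes at the generic point of $\Delta$. Its Frobenius pushforward is therefore killed by $\tau$, because $X$ is integral. So $\tau$ induces a map $\Fr^e_*L\to\cO_X$ sending $s$ to $1$. In other words, $\cO_X\to\Fr^e_*\cO_X(C)$ has a left inverse for the ample divisor $C=\{s=0\}$.

  If $x\notin C$, then $m$ generates $M_L$ at $(x,x)$. Since $Im=0$, the ideal $I\cO_\Gamma$ vanishes at $(x,x)$. This says that $f$ is unramified at $x$, and hence \'etale there. So $X\setminus C$ is smooth and affine, and $X$ is globally $F$-regular by (F1).
\end{proof}

\section{Diagonal Dimension and Comparison to the Toric Case}
\label{sec:ddim}

\begin{proof}[Proof of Corollary~\ref{cor:ddim}]
  Set $d=\dim X$. Only the inequality $\Ddim X\leq d$ needs to be proved. In case (2), it follows from Theorem~\ref{thm:frobenius}. The final assertion then follows from (F2).

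  In case (1), let $q':U\to X'$ be the good quotient, let $\nu:X'\to X$ be the proper surjection, and set $q=\nu q'$. For every representation $W$, the complex
  \[(W\otimes Rq_*\cO_U)^G=R\nu_*\cM_W\]
  is bounded with coherent cohomology, and so it is perfect. For the trivial representation it is $R\nu_*\cO_{X'}$. By (R3), the natural map in Proposition~\ref{prop:factorization} has a left inverse. Hence $\cO_\Delta$ is a direct summand of $\Phi(F)$. This object is an iterated extension of the $d+1$ objects $\Phi(F_i)[i]$, and by \eqref{eq:kunneth} each of them is a finite sum of external products of perfect complexes.
\end{proof}

The toric resolutions of \cite{HHL24,Yan26} resolve the diagonal exactly. The next remark shows that this is not possible in the setting of Theorem~\ref{thm:frobenius}, and that its hypothesis cannot be weakened to Frobenius splitting.

\begin{remark}
  \label{rem:sharp}
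  Let $X$ be the reduction of a smooth cubic threefold modulo a large prime. It is globally $F$-regular by (F2), and its third Betti number is $10$. If $\cO_\Delta$ had a finite resolution by sums of external products, then the $\ell$-adic class of $\Delta$ would be a sum of products of classes of even degree. It would then act as zero on $H^3$, although it acts as the identity. So the complementary summand in Theorem~\ref{thm:frobenius} cannot be removed, whatever length is allowed.

  An ordinary elliptic curve is Frobenius split, but its diagonal dimension is $2$ by \cite{Ola21}.
\end{remark}

There is no such cohomological obstruction for the Grassmannians of Example~\ref{ex:grassmannian} or for toric varieties, where the summand $\cE$ of Theorem~\ref{thm:linear} can be taken to be zero. Whether this can be arranged for every reductive group remains open. A positive answer would replace $\dim X+1$ by $\dim X$ in Corollary~\ref{cor:syzygy}(2).

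\end{document}
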